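\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sep}{\mathcal{S}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}

\title[Positive entropy for convex billiards]
{Positive metric entropy for billiards on convex $C^2$ tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lyapunov exponents of billiards inside planar $C^2$ curves of positive curvature.
We show that every such table can be $C^2$-approximated by a table of class $C^{2+1/4}$ with positive metric entropy, whose exponents are non-zero outside a set of arbitrarily small measure.
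Moreover, the tables with non-zero exponents almost everywhere are prevalent, hence dense, in the $C^2$ topology.
\end{abstract}

\maketitle

\section{Introduction}

The billiard inside a convex curve is one of the oldest models of conservative dynamics.
Its behaviour depends strongly on the regularity of the boundary.
A sufficiently smooth table of positive curvature has a set of positive measure filled by invariant curves~\cite{La}, whereas the stadium, whose curvature jumps at four points, is ergodic and has positive metric entropy~\cite{Bu}.

A long-standing problem is to construct a convex table of class $C^2$ with positive metric entropy (see the survey~\cite{Gu}).
Equivalently, under mild extra regularity, one asks for non-zero Lyapunov exponents on a set of positive Liouville measure.

The mechanism of the stadium was extended to large classes of focusing arcs by Wojtkowski~\cite{W}, Markarian~\cite{Mk} and Donnay~\cite{D}.
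It relies on invariant cones, and the convex tables obtained in this way have corners or jumps of curvature.
Smoothing the jumps can create elliptic orbits~\cite{BG}.
Generic smooth convex tables have positive topological entropy (see~\cite{BDLGT} and references therein), but the horseshoes responsible for it have zero measure.
For surface diffeomorphisms, Berger and Turaev~\cite{BT} obtain positive metric entropy by perturbations localized in phase space.
A deformation of a table is never of this kind, since it affects all the lines through the deformed arc.

Our method has a point in common with the mechanism used by Bessa and Lopes Dias~\cite{BL}, after Ma\~n\'e, to prove the Newhouse dichotomy for Hamiltonians.
There an orbit is kept fixed while its linearization is slightly modified at many disjoint places, by Franks' lemma.
The modifications accumulate, and by turning the unstable direction onto the stable one they cancel the growth of the derivative.
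We use a similar freedom for the opposite purpose.
In a billiard, one can change the curvature at a collision point without moving the orbit, provided the point is visited only once (cf.~\cite{Vi}).
We make these changes at random, at all scales, and once and for all.
One scale produces exponential growth up to a large finite time.
The finer ones keep the unstable direction away from the stable one, so that this growth is never cancelled.

\medskip

Let $\Tt=\Rr/2\pi\Zz$.
We describe a table by its support function, and denote by
$$
\BB=\{h\in C^2(\Tt)\colon h+h''>0\}
$$
the space of convex $C^2$ tables with positive curvature, endowed with the $C^2$ norm.
The boundary is a $C^{2+\beta}$ curve if $h\in C^{2+\beta}(\Tt)$.
We write $T_h$ for the billiard map, $\mu_h$ for the Liouville probability measure and $\lambda_h\geq0$ for the upper Lyapunov exponent, defined $\mu_h$-almost everywhere.

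\begin{maintheorem}\label{thm1}
For every $h_*\in\BB$ and $\epsilon>0$ there is a table $h\in\BB$ of class $C^{2+1/4}$ such that $\|h-h_*\|_{C^2}<\epsilon$,
$$
\mu_h\{\lambda_h>0\}>1-\epsilon,
$$
and $T_h$ has positive metric entropy with respect to $\mu_h$.
\end{maintheorem}

In particular, there are such tables arbitrarily $C^2$-close to the disc.
If we require only continuity of the curvature, the exceptional set disappears, and the property becomes typical.
Recall from~\cite{HSY} that a Borel subset $S$ of a Banach space is \emph{shy} if some compactly supported Borel probability vanishes on all translates of $S$.
Countable unions of shy sets are shy, and shy sets have empty interior.
A subset of $\BB$ is \emph{prevalent} if its complement in $\BB$ is shy in $C^2(\Tt)$.

\begin{maintheorem}\label{thm2}
The set of tables $h\in\BB$ such that $\lambda_h>0$ holds $\mu_h$-almost everywhere is prevalent. In particular, it is dense in $\BB$.
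\end{maintheorem}

This may be compared with the Bochi--Ma\~n\'e theorem~\cite{Bo}, by which a $C^1$-generic area-preserving surface diffeomorphism is Anosov or has zero exponents almost everywhere.
By~\cite{La}, Theorem~\ref{thm2} has no analogue for very smooth tables.
We do not know if Theorem~\ref{thm1} holds with $h\in C^\infty$; the obstacle is Proposition~\ref{sep} below.
We make no claim about ergodicity, nor about the entropy of the tables in Theorem~\ref{thm2}, to which Pesin's formula need not apply.

Several ingredients have antecedents elsewhere.
Multiscale random series were used by Chulaevsky~\cite{Ch} to decouple the values of a potential along a given orbit.
The finite time growth is a version of Furstenberg's theorem~\cite{F}, proved by an $L^2$ estimate in the spirit of~\cite{SVW}.
The control of cancellations between successive time scales is familiar for quasi-periodic cocycles~\cite{Y,GS}.
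In those works the base dynamics is given in advance, and in~\cite{BXY} the noise is renewed at each iterate.
Here the table is fixed and its randomness also determines the orbits.
The main new point is therefore a quantitative bound on how closely an orbit returns to one of its own collision points.
Qualitative statements of this type for periodic orbits are in~\cite{St}, and quantitative ones for periodic orbits of diffeomorphisms in~\cite{KH}.

\medskip

Section~\ref{prelim} introduces the random tables and two perturbation lemmas.
Theorem~\ref{thm1} is proved in section~\ref{proof1} and Theorem~\ref{thm2} in section~\ref{proof2}.

\section{Preliminaries}\label{prelim}

\subsection{Notations and basic definitions}

We identify the plane with $\mathbb{C}$ and write $|\psi-\psi'|$ for the distance in $\Tt$.
For $h\in\BB$, the boundary point with outer normal $e^{i\psi}$ is
$$
\zeta(\psi)=(h(\psi)+ih'(\psi))e^{i\psi}.
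$$
Thus $\zeta'=i\rho e^{i\psi}$, where $\rho=h+h''$ is the radius of curvature, and the perimeter is $\int h$.
We assume that $K^{-1}\le\rho\le K$.
The letters $c,C$ denote positive constants, which may change from line to line and, for the moment, depend only on $K$.

The line $\{\xi\colon\langle\xi,e^{i\varphi}\rangle=p\}$, oriented by $ie^{i\varphi}$, has coordinates $(\varphi,p)$.
The \emph{area} of a set of lines refers to $d\varphi\,dp$.
A \emph{collision} is a point $x=(\psi,\delta)$ of $X=\Tt\times(0,\pi)$.
As in~\cite{BM}, its incoming and outgoing lines are
\begin{equation}\label{lines}
L^\pm(x)=\big(\psi\pm\delta,\ h(\psi)\cos\delta\pm h'(\psi)\sin\delta\big).
\end{equation}
Both $L^\pm$ are bijections from $X$ onto the set of lines meeting the interior of the table, and $T_h=(L^-)^{-1}\circ L^+$.
Both pull the area back to $\rho(\psi)\sin\delta\,d\psi\,d\delta$.
Dividing this measure by twice the perimeter we get $\mu_h$.

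Along an orbit $T_h^kx=(\psi_k,\delta_k)$ we put
$$
\sigma_k=\sin\delta_k,\qquad
\ell_k=|\zeta(\psi_{k+1})-\zeta(\psi_k)|,\qquad
\kappa_k=2/\rho(\psi_k),
$$
and $Y_k=(\psi_k,\delta_k,h(\psi_k),h'(\psi_k))$.
Notice that $Y_k$ determines the collision point and both lines through it, but not $\kappa_k$.

\subsection{The derivative cocycle}

Define matrices in $\operatorname{SL}(2,\Rr)$ by
$$
R(t)=\begin{pmatrix}1&0\\-t&1\end{pmatrix},
\qquad
F_k=\frac{1}{\sqrt{\sigma_k\sigma_{k+1}}}
\begin{pmatrix}\sigma_k&\ell_k\\0&\sigma_{k+1}\end{pmatrix},
$$
and let $R_k=R(\kappa_k)$ and $A_n=F_{n-1}R_{n-1}\cdots F_0R_0$.
The matrix $F_k$ depends only on $Y_k$ and $Y_{k+1}$.
The next facts are classical; we include the proof because of the low regularity.

\begin{lemma}\label{basic}
Let $h\in\BB$ with $K^{-1}\le\rho\le K$.
\begin{enumerate}
\item The ratio of any two of $\sigma_0,\sigma_1,\ell_0,|\psi_1-\psi_0|$ lies in $[c,C]$. So the three non-zero entries of $F_k$ lie in $[c,C]$.
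\item In the coordinates $(\psi_0,\psi_1)$ the measure $\mu_h$ has density at most $C$, and $T_h$ extends to a $C^1$ diffeomorphism of $\Tt^2$. This is of class $C^{1+\beta}$ if $h\in C^{2+\beta}$, $0<\beta<1$.
\item Almost everywhere, $\lambda_h=\lim_n\frac1n\log\|A_n\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\psi_1-\psi_0\in[-\pi,\pi]$. Integrating $\zeta'$ gives
\begin{equation}\label{chord}
\begin{split}
\ell_0&=|w|\,\Big|\int_0^1\rho(\psi_1-tw)e^{-itw}\,dt\Big|,\\
\ell_0\sigma_1&=w^2\int_0^1\rho(\psi_1-tw)\frac{\sin tw}{w}\,dt,
\end{split}
\end{equation}
and a symmetric formula for $\ell_0\sigma_0$.
The factors multiplying $|w|$ and $w^2$ lie in $[c,C]$, which proves (1).

Let $\phi(\psi_0,\psi_1)\in\Rr/\pi\Zz$ be the angle of the normal to the chord, with $\phi(\psi,\psi)=\psi$.
This function is continuous, and off the diagonal
$$
\partial_{\psi_0}\phi=\rho(\psi_0)\sigma_0/\ell_0,
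\qquad
\partial_{\psi_1}\phi=\rho(\psi_1)\sigma_1/\ell_0.
$$
By \eqref{chord} both derivatives extend to positive continuous functions on $\Tt^2$, which are $\beta$-H\"older if $\rho$ is.
With one variable fixed, $\phi$ is a diffeomorphism onto $\Rr/\pi\Zz$.
The reflection law reads
\begin{equation}\label{law}
\phi(\psi_{k-1},\psi_k)+\phi(\psi_k,\psi_{k+1})=2\psi_k \pmod\pi,
\end{equation}
and $\delta_0=\phi-\psi_0 \pmod\pi$.
So (2) follows from the implicit function theorem.

Finally, put $y_k=(-1)^k\rho(\psi_k)\sigma_k\,d\psi_k$ and $y_k'=(y_k-y_{k-1})/\ell_{k-1}$.
Differentiating \eqref{law} we get $y'_{k+1}=y_k'-\kappa_ky_k/\sigma_k$.
Hence $F_kR_k$ is the derivative in the variables $(\sigma_k^{-1/2}y_k,\sigma_k^{1/2}y_k')$.
Up to sign, the two bounded cocycles are measurably conjugate, and by Poincar\'e recurrence they have the same exponents.
\end{proof}

We will use the following form of Pesin's formula.

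\begin{theorem}[Pesin~\cite{P}, Ma\~n\'e~\cite{M}]\label{pesin}
If a $C^{1+\beta}$ diffeomorphism of a closed manifold, $\beta>0$, preserves an absolutely continuous probability measure, then its metric entropy is the integral of the sum of the positive Lyapunov exponents.
\end{theorem}

\subsection{Random tables}

For $j\geq3$ let $r_j=2\pi2^{-j}$ and $Z_j=r_j\Zz/2\pi\Zz$.
The intervals $I_z=[z-r_j/2,z+r_j/2)$, $z\in Z_j$, form a partition of $\Tt$ (the index $j$ will be clear from the context).
Fix smooth functions $b_0,b_1,b_2$ with compact support in $(-1,1)$ and zero integral, such that $b_a(u)=u^a$ for $|u|\le1/2$.

Let $\omega=(t_{j,z,a})$ be a family of independent variables, uniformly distributed in $[-1,1]$, and call $(\Omega,\Pp)$ the corresponding product space.
Given $h_0\in\BB$ and a summable sequence of \emph{amplitudes} $\alpha_j>0$, define
\begin{equation}\label{series}
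h_\omega(\psi)=h_0(\psi)+\sum_{j\geq3}\alpha_jr_j^2\sum_{z\in Z_j}\sum_{a=0}^2t_{j,z,a}\,b_a\Big(\frac{\psi-z}{r_j}\Big).
\end{equation}
The $j$th term is called \emph{layer} $j$.
Its $C^2$ norm is at most $C_0\alpha_j$ and its $C^3$ norm at most $C_0\alpha_j/r_j$, with $C_0$ absolute.
All the tables $h_\omega$ have the same perimeter.

We say that $h_0$ and $(\alpha_j)$ are \emph{$(K,\epsilon_0)$-admissible} if
\begin{equation}\label{adm}
\epsilon_0r_j^{1/4}\le\alpha_j\le1
\quad\text{and}\quad
K^{-1}\le h_\omega+h_\omega''\le K
\end{equation}
for all $j$ and $\omega$.
We assume this from now on.
The constants $c,C$ may depend on $K$ and $\epsilon_0$, \emph{but not on $h_0$ or on the amplitudes}.

We work with the probability $dm=d\mu_{h_\omega}(x)\,d\Pp(\omega)$ on $\Omega\times X$.
It is invariant under $(\omega,x)\mapsto(\omega,T_{h_\omega}x)$, so any statement about the collision $0$ applies to the collision $k$ as well.
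Its density with respect to $d\Pp\,d\psi\,d\delta$ is at most $C\sin\delta$.
We abbreviate $h=h_\omega$, $\lambda=\lambda_h(x)$ and $L^\pm=L^\pm(x)$.

\subsection{Perturbation lemmas}

Fix $j$. For $z\in Z_j$ let $\omega^z$ be obtained from $\omega$ by setting $t_{j,z,0},t_{j,z,1},t_{j,z,2}$ equal to zero, and let $h^z=h_{\omega^z}$.
We say that the collision $0$ is \emph{$j$-isolated} in a time interval $J\ni0$ if $|\psi_k-\psi_0|\geq4r_j$ for all $k\in J\setminus\{0\}$.

Suppose that this holds and that $\psi_0\in I_z$.
Then $h=h^z$ near each $\psi_k$, $k\in J\setminus\{0\}$.
By \eqref{lines} and the bijectivity of $L^\pm$, we have the following \emph{locality property}:
\begin{quote}
for $k\in J$, the data $(Y_k,\kappa_k)$ with $k<0$ are those of the backward orbit of the line $L^-$ in the table $h^z$, and the data with $k>0$ are those of the forward orbit of $L^+$ in $h^z$.
\end{quote}
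In particular they are functions of $\omega^z$ and $Y_0$.

The first lemma says that the incoming line does not predict the outgoing one.

\begin{lemma}\label{direction}
Let $j\geq3$, $\tau,v>0$, and let $E$ be an event on which $|\cos\delta_0|\geq\tau$.
Suppose that for each $z\in Z_j$ there is a measurable family $S_z(\omega^z,L^-)$ of sets of lines, of area at most $v$, such that $L^+\in S_z(\omega^z,L^-)$ on $E\cap\{\psi_0\in I_z\}$.
Then
$$
m(E)\le \frac{Cv}{\tau\alpha_j^2r_j^3}.
$$
\end{lemma}

\begin{proof}
Fix $z$ and write $t_a=t_{j,z,a}$. For $\psi\in I_z$,
\begin{equation}\label{poly}
h(\psi)=h^z(\psi)+\alpha_jr_j^2(t_0+t_1u+t_2u^2),
\qquad u=(\psi-z)/r_j.
\end{equation}
Fix also $\omega^z$ and $t_2$, and consider the map $(\psi,\delta,t_0,t_1)\mapsto(L^-,L^+)$.
The angles $\psi\pm\delta$ determine $(\psi,\delta)$, with Jacobian $2$.
For given $(\psi,\delta)$, the two $p$-coordinates in \eqref{lines} are affine in $(t_0,t_1)$, with determinant $2\alpha_j^2r_j^3\sin\delta\cos\delta$.
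Therefore the part of $m$ where $\psi_0\in I_z$ and $|\cos\delta_0|\geq\tau$ is sent to a measure on pairs of lines with density at most $C/(\tau\alpha_j^2r_j^3)$.

The line $L^-$ passes within $Cr_j$ of the boundary point of $h^z$ with parameter $z$, so it belongs to a fixed set of area at most $Cr_j$.
Hence $m(E\cap\{\psi_0\in I_z\})\le Cr_jv/(\tau\alpha_j^2r_j^3)$.
Sum over the $2\pi/r_j$ values of $z$.
\end{proof}

The second is our probabilistic substitute for Franks' lemma: the orbit does not predict the curvature.

\begin{lemma}\label{curvature}
Let $j\geq3$, $\eta>0$, and let $E$ be an event.
Suppose that for each $z\in Z_j$ there is a measurable function $\Xi_z$ such that $|\kappa_0-\Xi_z(\omega^z,Y_0)|\le\eta$ on $E\cap\{\psi_0\in I_z\}$.
Then $m(E)\le C\eta/\alpha_j$.
\end{lemma}

\begin{proof}
Fix $(\psi,\delta)$ with $\psi\in I_z$, and fix $\omega^z$.
With $u$ as in \eqref{poly}, put
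$$
(v_0,v_1,v_2)=(t_0+t_1u+t_2u^2,\ t_1+2t_2u,\ 2t_2).
$$
This vector is bounded and has bounded density.
The values of $h-h^z$ and of its first two derivatives at $\psi$ are $\alpha_jr_j^2v_0$, $\alpha_jr_jv_1$ and $\alpha_jv_2$.
So $(v_0,v_1)$ determines $Y_0$, and the hypothesis then confines $v_2$ to an interval of length $C\eta/\alpha_j$.
Integrate over the remaining variables.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{proof1}

We first bound from below the distance between the collision points of a typical orbit segment.
This tells us which layer acts independently at all of them.
That layer is then used twice, to produce growth and to prevent its cancellation.

\subsection{Separation of the collisions}

Fix $\theta=1.99$ and $\gamma=0.995$, so that $\log_2\theta<\gamma<1$.
Let $\Sep_n$ be the event
$$
|\psi_i-\psi_k|\geq e^{-n^\gamma}\quad\text{for all }0\le i<k\le n,
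$$
and let $j(n)$ be the least $j\geq3$ with $4r_j\le e^{-n^\gamma}$.
On $\Sep_n$ all the collisions $0,\dots,n$ are $j(n)$-isolated in $[0,n]$. By \eqref{adm},
\begin{equation}\label{amp}
\alpha_{j(n)}\geq c\,e^{-n^\gamma/4}.
\end{equation}

\begin{proposition}\label{sep}
For every $n\geq1$ we have $m(\Sep_n)\geq1-C/n$.
\end{proposition}

\begin{proof}
Let $q(n,s)$ be the probability that $|\psi_k-\psi_0|<s$ for some $1\le k\le n$.
We claim that
\begin{equation}\label{rec}
q(2n,u^\theta)\le Cn^2\big(q(n,u)+u^{1/100}\big),\qquad 0<u<1.
\end{equation}
We may assume that $u$ is small.
Put $s=u^\theta$ and $\tau=u^{1/100}$, and choose layers $j\le j'$ with
$$
r=r_j\in(u/8,u/4],\qquad r'=r_{j'}\in(r^{14/9}/2,\,r^{14/9}].
$$
Let $\NN$ be the event that, among the collisions $0,\dots,2n$, two whose indices differ by at most $n$ are at distance less than $u$, or one has $\sin\delta_i|\cos\delta_i|<\tau$.
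By invariance,
$$
m(\NN)\le Cn\,(q(n,u)+\tau).
$$
Outside $\NN$, a return $|\psi_k-\psi_0|<s$ with $1\le k\le2n$ must have $k>n$.
Fix such a $k$. We bound the probability of this return outside $\NN$ by distinguishing two cases.

\smallskip
\emph{Case 1: the collision $k-1$ is $j'$-isolated in $[0,k]$.}
We apply Lemma~\ref{direction} at this collision, with the layer $j'$.
Let $\psi_{k-1}\in I_z$, and let $L^\pm$ be its lines.
By locality, $\psi_0$ is a function of $(\omega^z,L^-)$.
Moreover $L^+$ meets the arc $\Sigma_1$ of the boundary of $h^z$ with parameters $|\psi-\psi_0|<s$, whose diameter is at most $Cs$.

Let $\Sigma_2$ be the set of points where $L^-$ leaves, with $\sin\delta\geq\tau$, some table having the given $\omega^z$.
Any two such tables $h,\tilde h$ differ by at most $C\alpha_{j'}r'^2$.
Suppose that the exit point $\tilde\xi$ for $\tilde h$ lies at distance $d$ beyond the exit point $\xi$ for $h$, the latter with coordinates $(\psi,\delta)$.
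Then
$$
d\sin\delta=\langle\tilde\xi-\xi,e^{i\psi}\rangle\le\tilde h(\psi)-h(\psi).
$$
So $\Sigma_2$ has diameter at most $C\alpha_{j'}r'^2/\tau$.

By Lemma~\ref{basic}, $L^+$ joins a point of $\Sigma_2$ to a point of $\Sigma_1$ at distance at least $c\tau$.
For sets of diameters $d_1,d_2$, the lines with this property have area at most $Cd_1d_2/\tau$.
Indeed, their angles lie in a set of measure $C(d_1+d_2)/\tau$, and for each angle $p$ lies in an interval of length $\min\{d_1,d_2\}$.
We can thus take $v=C\alpha_{j'}r'^2s/\tau^2$, and Case 1 has probability at most
$$
\frac{Cs}{\tau^3\alpha_{j'}r'}\le\frac{Cs}{\tau^3r'^{5/4}}\le\frac{Cs}{\tau^3r^{35/18}}.
$$

\smallskip
\emph{Case 2: $|\psi_{k-1}-\psi_i|<4r'$ for some $i\in[0,k]$, $i\neq k-1$.}
Since we are outside $\NN$ and $4r'\le u$, we have $k-1-i>n$. Hence
$$
0\le i<n<k-1.
$$
The collision $n$ is $j$-isolated in $[0,2n]$, again because we are outside $\NN$.
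We fix $i$ and apply Lemma~\ref{direction} at the collision $n$, with the layer $j$.
By locality, $\psi_0$ and $\psi_i$ are functions of $(\omega^z,L^-)$.
Also, $\psi_{k-1}$ and $\psi_k$ are two consecutive collisions, of given ranks, of the line $L^+$ in the table $h^z$.
They must fall in prescribed intervals of lengths $8r'$ and $2s$.
The billiard in $h^z$ preserves area, so by Lemma~\ref{basic}(2) we can take $v=Csr'$.
Summing over $i$, Case 2 has probability at most
$$
\frac{Cnsr'}{\tau\alpha_j^2r^3}\le\frac{Cnsr'}{\tau r^{7/2}}\le\frac{Cns}{\tau r^{35/18}}.
$$

Since $\theta-\frac3{100}-\frac{35}{18}>\frac1{100}$, both bounds are at most $Cnu^{1/100}$.
Summing over $k$ proves \eqref{rec}.

Now let $Q_i=q(2^i,u^{\theta^i})+u^{1/100}$.
Lemma~\ref{basic}(2) gives $Q_0\le Cu^{1/100}$, and \eqref{rec} gives $Q_{i+1}\le C4^iQ_i$.
Therefore $Q_i\le e^{Ci^2}u^{1/100}$ for $i\geq1$.
Given $n$, take $i$ with $2^{i-1}<n\le2^i$, and $u=e^{-i^3}$.
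If $n\geq C$, then $i^3\theta^i\le n^\gamma$ and $Q_i\le n^{-2}$.
It follows that $1-m(\Sep_n)\le n\,q(n,e^{-n^\gamma})\le1/n$.
\end{proof}

\subsection{Growth in finite time}

For $B\in\operatorname{SL}(2,\Rr)$ let $U_BG=G\circ B^{-1}$, an isometry of the real space $L^2(\Rr^2)$.
For a probability $\nu$ on $[0,2K]$ put $\RR_\nu=\int U_{R(t)}\,d\nu(t)$.
We call $\nu$ \emph{$\eta$-spread} if every closed interval of length $\eta$ has $\nu$-measure at most $1/2$.

\begin{lemma}\label{shears}
Let $0<\eta<1$, let $\nu_0,\nu_1$ be $\eta$-spread, and let $F$ be any of the matrices $F_k$.
Then $\|\RR_{\nu_1}U_F\RR_{\nu_0}\|\le1-c\eta^2$.
\end{lemma}

\begin{proof}
Let $\Gamma_\Lambda=\{|y_2|\le\Lambda|y_1|\}$.
By Lemma~\ref{basic}(1) there is $\Lambda$, depending only on $K$, such that $\Gamma_\Lambda\cup F^{-1}\Gamma_\Lambda=\Rr^2$.
Put $\Gamma=\Gamma_{\Lambda+2K}$.

Let $\|G\|\le1$.
The shear $R(t)$ translates the slope $y_2/y_1$ by $-t$.
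So the integral of $G^2$ over a sector whose slopes fill an interval of length $|t|$ is the difference of the integrals of $G^2$ and $(U_{R(t)}G)^2$ over one and the same set.
It is therefore at most $2\|G-U_{R(t)}G\|$.
If $|t|\geq\eta/2$, then $C/\eta$ such sectors cover $\Gamma$.
Two independent variables $t,t'$ with an $\eta$-spread law $\nu$ satisfy $|t-t'|\geq\eta/2$ with probability at least $1/2$. Hence
\begin{equation}\label{hardy}
\Big(\int_\Gamma G^2\Big)^2
\le\frac C{\eta^2}\,\Ee\|U_{R(t)}G-U_{R(t')}G\|^2
=\frac{2C}{\eta^2}\big(\|G\|^2-\|\RR_\nu G\|^2\big).
\end{equation}

Take $\|G\|=1$, $G'=\RR_{\nu_0}G$ and $d^2=1-\|\RR_{\nu_1}U_FG'\|^2$.
Since all the operators are contractions, \eqref{hardy} applied to $G$ and to $U_FG'$ gives
$$
\int_\Gamma G^2\le Cd/\eta,\qquad \int_{F^{-1}\Gamma}G'^2\le Cd/\eta.
$$
As $R(t)^{-1}\Gamma_\Lambda\subset\Gamma$ for $0\le t\le2K$, Jensen's inequality gives $\int_{\Gamma_\Lambda}G'^2\le\int_\Gamma G^2$.
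Thus $1-d^2\le\|G'\|^2\le Cd/\eta$, and $d\geq c\eta$.
\end{proof}

\begin{proposition}\label{growth}
For every $n\geq1$ and $0<\eta<1$,
$$
m\big\{\log\|A_n\|<c\eta^2n\big\}\le C\Big(\frac{\eta}{\alpha_{j(n)}}+\frac1{\eta^2n}\Big).
$$
\end{proposition}

\begin{proof}
We may assume $n\geq4$.
Put $j=j(n)$, and let $\GG$ be the $\sigma$-algebra generated by $Y_0,\dots,Y_n$ and by the variables of all the layers other than $j$.
The event $\Sep_n$ and the matrices $F_0,\dots,F_{n-1}$ are $\GG$-measurable.

We claim that, on $\Sep_n$, the variables $\kappa_0,\dots,\kappa_n$ are conditionally independent given $\GG$.
Fix the other layers, and points $z_0,\dots,z_n\in Z_j$ at mutual distances at least $3r_j$.
The events $\{\psi_k\in I_{z_k},\ 0\le k\le n\}$ are $\GG$-measurable and cover $\Sep_n$.
The restriction of $h$ to $I_{z_k}$ depends only on the variables of the layer $j$ attached to $z_k$ and $z_k\pm r_j$.
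These $n+1$ restrictions are therefore independent.

For a line $L$, let $\Pi_k(L,dY\,d\kappa)$ be the law of the data of the collision having incoming line $L$, restricted to the event that there is one with parameter in $I_{z_k}$.
By \eqref{lines}, this event and these data involve only $h|_{I_{z_k}}$.
Under $m$, the first incoming line $L_0$ is distributed by a fixed multiple of the area.
So on the event under consideration the law of $(Y_k,\kappa_k)_{0\le k\le n}$ is the marginal of a constant multiple of
$$
dL_0\ \Pi_0(L_0,dY_0\,d\kappa_0)\prod_{k=1}^n\Pi_k\big(L^+(Y_{k-1}),dY_k\,d\kappa_k\big).
$$
No kernel depends on the preceding values of $\kappa$, and $Y_0$ determines $L_0$.
Disintegrating each kernel with respect to $Y_k$ proves the claim.

Let $\nu_k$ be the conditional law of $\kappa_k$, and $\Xi_k$ its least median.
Call $k$ \emph{bad} if $\nu_k([\Xi_k-\eta,\Xi_k+\eta])>1/2$.
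An interval of measure larger than $1/2$ contains $\Xi_k$, so $\nu_k$ is $\eta$-spread when $k$ is not bad.
On $\Sep_n\cap\{\psi_k\in I_z\}$, locality shows that $\Xi_k$ is a function of $\omega^z$ and $Y_k$.
By Lemma~\ref{curvature},
$$
m(\Sep_n\cap\{k\text{ is bad}\})\le2\,m(\Sep_n\cap\{|\kappa_k-\Xi_k|\le\eta\})\le C\eta/\alpha_j.
$$
Hence, outside a $\GG$-measurable event of probability $C\eta/\alpha_j+C/n$, the event $\Sep_n$ holds and at most $n/8$ indices are bad.
Then at least $n/4$ of the pairs $(2i,2i+1)$ in $[0,n-1]$ contain no bad index.
By conditional independence and Lemma~\ref{shears},
$$
\|\Ee(U_{A_n}\,|\,\GG)\|=\|U_{F_{n-1}}\RR_{\nu_{n-1}}\cdots U_{F_0}\RR_{\nu_0}\|\le(1-c\eta^2)^{n/4}.
$$

If $D$ is the unit disc, then $D\cap BD$ contains an ellipse with semi-axes $1$ and $\|B\|^{-1}$.
So $\langle U_B1_D,1_D\rangle\geq\|1_D\|^2/\|B\|$.
We conclude, with a new $c$, that $\Ee(\|A_n\|^{-1}\,|\,\GG)\le e^{-2c\eta^2n}$.
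By Markov's inequality, $\log\|A_n\|<c\eta^2n$ has conditional probability at most $e^{-c\eta^2n}\le C/(\eta^2n)$.
\end{proof}

\subsection{Absence of cancellation}

Subadditivity bounds the exponent from above by the finite time growth.
The next proposition gives the opposite inequality on average.

\begin{proposition}\label{cancel}
For every $n\geq1$,
$$
\frac1n\int\log\|A_n\|\,dm-\int\lambda\,dm\le Cn^{\gamma-1}.
$$
\end{proposition}

\begin{proof}
Call $a_n$ the first term. Since $a_n\to\int\lambda\,dm$, it suffices to prove that $a_n-a_{2n}\le Cn^{\gamma-1}$, and to sum along $n,2n,4n,\dots$
We may assume that $n$ is large.

Consider the collisions $-n,\dots,n$, and put
$$
A^-=F_{-1}R_{-1}\cdots F_{-n}R_{-n},\qquad
A^+=F_{n-1}R_{n-1}\cdots F_2R_2F_1.
$$
Neither matrix involves $\kappa_0$ or $\kappa_1$, and $A_n=A^+R_1F_0R_0$.
The defect
$$
D_n=\log\|A_n\|+\log\|A^-\|-\log\|A_nA^-\|
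$$
lies in $[0,Cn]$, and its integral is $2n(a_n-a_{2n})$.

Choose, as measurable functions of $A^-$ and $A^+$ respectively, a unit vector $u$ in the image of a most expanded direction of $A^-$, and a unit vector $w$ most expanded by $A^+$.
For every matrix $B$ we have $\|A^+BA^-\|\geq\|A^+\|\,\|A^-\|\,|\langle w,Bu\rangle|$. Therefore
\begin{equation}\label{defect}
D_n\le C-\log|\Delta|,\qquad \Delta=\langle w,R_1F_0R_0u\rangle.
\end{equation}

The quantity $\Delta$ is affine in each of $\kappa_0$ and $\kappa_1$.
We check that one of the two slopes is bounded below when $|\Delta|$ is small. Put
$$
u^0=R_0u,\quad u^1=F_0u^0,\quad w^1=R_1^{T}w,\quad w^0=F_0^{T}w^1.
$$
These vectors have norms in $[c,C]$, and for $i=0,1$, with subscripts denoting components,
$$
\Delta=\langle w^i,u^i\rangle,\qquad
\partial\Delta/\partial\kappa_i=-u^i_1w^i_2.
$$
The upper right entry of $F_0$ is at least $c$, so $|u^i_1|\geq c$ for some $i$.
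For this $i$ we get $|w_1^i|\le C(|\Delta|+|w_2^i|)$.
If $|\Delta|$ is small enough, it follows that $|w_2^i|\geq c$, and so $|\partial\Delta/\partial\kappa_i|\geq c$.
In that case $\kappa_i$ is within $C|\Delta|$ of the zero of $\Delta$, regarded as a function of $\kappa_i$ alone.

Let $\Sep$ be the event $\Sep_{2n}$ shifted to the times $-n,\dots,n$, and let $j=j(2n)$.
On $\Sep\cap\{\psi_i\in I_z\}$ that zero is a function of $\omega^z$ and $Y_i$, by locality.
Lemma~\ref{curvature}, applied for $i=0$ and for $i=1$, gives
$$
m(\Sep\cap\{|\Delta|<\alpha_j/n\})\le C/n.
$$
Together with Proposition~\ref{sep}, \eqref{defect} and \eqref{amp}, this yields
$$
\int D_n\,dm\le C+\log(n/\alpha_j)+Cn\cdot\frac Cn\le Cn^\gamma.\qedhere
$$
\end{proof}

Combining the last two propositions we obtain the estimate behind both theorems.

\begin{proposition}\label{main}
For every $n\geq1$ and $0<\eta<1$,
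$$
m\{\lambda<c\eta^2\}\le C\Big(\frac{\eta}{\alpha_{j(n)}}+\frac{n^{\gamma-1}}{\eta^2}\Big).
$$
\end{proposition}

\begin{proof}
Let $b=c\eta^2$, with $c$ as in Proposition~\ref{growth}.
Let $g$ be the conditional expectation of $\frac1n\log\|A_n\|\geq0$ with respect to the $\sigma$-algebra of invariant sets.
The set $E=\{g<b/2\}$ is invariant, so $\log\|A_n\|<bn$ on at least half of it. Thus
$$
m(E)\le2\,m\{\log\|A_n\|<bn\}.
$$
By the subadditive ergodic theorem $g\geq\lambda$.
Hence Proposition~\ref{cancel} gives $m\{g-\lambda>b/4\}\le Cn^{\gamma-1}/b$.
Outside these two sets, $\lambda\geq b/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

We may assume $\epsilon<1$.
Choose a $C^\infty$ table $h_0$ with $\|h_0-h_*\|_{C^2}<\epsilon/2$, and $K$ such that $2/K\le h_0+h_0''\le K/2$.
Take $0<\epsilon_0<1$ so small that, for any amplitudes with
$$
\sum_j\alpha_j\le\epsilon_0\Big(1+\sum_jr_j^{1/4}\Big),
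$$
the perturbation in \eqref{series} has $C^2$ norm less than $\epsilon/2$ and changes $\rho$ by less than $1/K$.

Given $n$, set
$$
\alpha_{j(n)}=\epsilon_0,\qquad \alpha_j=\epsilon_0r_j^{1/4}\quad\text{for }j\neq j(n).
$$
These data are $(K,\epsilon_0)$-admissible, so the constants of Proposition~\ref{main} do not depend on $n$.
Choosing first $\eta$ small and then $n$ large, we get $m\{\lambda=0\}<\epsilon$.
By Fubini's theorem there is $\omega$ such that $h=h_\omega$ satisfies $\mu_h\{\lambda_h>0\}>1-\epsilon$.
Moreover $\|h-h_*\|_{C^2}<\epsilon$.

The layer $j(n)$ is smooth.
The other layers contribute to $|h''(\psi)-h''(\psi')|$ at most
$$
C\sum_jr_j^{1/4}\min\{1,|\psi-\psi'|/r_j\}\le C|\psi-\psi'|^{1/4}.
$$
So $h\in C^{2+1/4}$.
By Lemma~\ref{basic}(2) and Theorem~\ref{pesin}, the entropy of $T_h$ equals $\int\lambda_h\,d\mu_h>0$.
This proves Theorem~\ref{thm1}.\qed

\section{Proof of Theorem \ref{thm2}}\label{proof2}

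The function $(h,x)\mapsto\limsup_n\frac1n\log\|A_n\|$ is Borel on $\BB\times X$.
Hence, for each integer $K\geq2$, so is the set
$$
S_K=\big\{h\in\BB\colon 2/K\le h+h''\le K/2,\ \ \mu_h\{\lambda_h=0\}>0\big\}.
$$
It is enough to show that every $S_K$ is shy.

This time we enlarge infinitely many amplitudes. Put
$$
\alpha_j=\epsilon_0r_j^{1/4}+\epsilon_0\sum_{i\geq1\colon j(2^i)=j}i^{-2}.
$$
The sequence is summable.
We take $\epsilon_0$ so small that $\alpha_j\le1$, and that the perturbation $f_\omega=h_\omega-h_0$ in \eqref{series} satisfies $|f_\omega+f_\omega''|\le1/(2K)$.
The map $\omega\mapsto f_\omega$ is continuous from the compact space $\Omega$ to $C^2(\Tt)$.
So the law of $f_\omega$ is a compactly supported probability.

Let $h_0\in C^2(\Tt)$. We must prove that $\Pp\{h_0+f_\omega\in S_K\}=0$.
We may suppose that $h_0+f_\omega\in S_K$ for at least one $\omega$.
Then all the functions $h_0+f_\omega$ have radius of curvature in $[K^{-1},K]$, and the data are $(K,\epsilon_0)$-admissible.
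Proposition~\ref{main}, with $n=2^i$ and $\eta=i^{-3}$, gives
$$
m\{\lambda=0\}\le C\big(i^{-1}+i^6\,2^{-(1-\gamma)i}\big),\qquad i\geq2.
$$
Letting $i\to\infty$ we obtain $m\{\lambda=0\}=0$.
By Fubini's theorem, for $\Pp$-almost every $\omega$ the table $h_\omega$ has positive exponent almost everywhere, and so does not belong to $S_K$.\qed

\begin{thebibliography}{99}

\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019), 1234--1288.

\bibitem{BDLGT} M. Bessa, G. Del Magno, J. Lopes Dias, J. P. Gaiv\~ao and M. J. Torres, \emph{Billiards in generic convex bodies have positive topological entropy}, Adv. Math. 442 (2024), 109592.

\bibitem{BL} M. Bessa and J. Lopes Dias, \emph{Hamiltonian elliptic dynamics on symplectic $4$-manifolds}, Proc. Amer. Math. Soc. 137 (2009), 585--592; arXiv:0801.3072.

\bibitem{BM} M. Bialy and A. E. Mironov, \emph{Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. 313 (2017), 102--126.

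\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017), 285--310.

\bibitem{Bo} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002), 1667--1696.

\bibitem{Bu} L. A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. 65 (1979), 295--312.

\bibitem{BG} L. A. Bunimovich and A. Grigo, \emph{Focusing components in typical chaotic billiards should be absolutely focusing}, Comm. Math. Phys. 293 (2010), 127--143.

\bibitem{Ch} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, J. Funct. Anal. 262 (2012), 1230--1250.

\bibitem{D} V. J. Donnay, \emph{Using integrability to produce chaos: billiards with positive entropy}, Comm. Math. Phys. 141 (1991), 225--257.

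\bibitem{F} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963), 377--428.

\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001), 155--203.

\bibitem{Gu} E. Gutkin, \emph{Billiard dynamics: an updated survey with the emphasis on open problems}, Chaos 22 (2012), 026116.

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem{KH} V. Kaloshin and B. R. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007), 89--170.

\bibitem{La} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973), 185--214.

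\bibitem{M} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981), 95--102; errata, 3 (1983), 159--160.

\bibitem{Mk} R. Markarian, \emph{Billiards with Pesin region of measure one}, Comm. Math. Phys. 118 (1988), 87--97.

\bibitem{P} Ya. B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), no.~4, 55--114.

\bibitem{SVW} C. Shubin, R. Vakilian and T. Wolff, \emph{Some harmonic analysis questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal. 8 (1998), 932--964.

\bibitem{St} L. Stojanov, \emph{Generic properties of periodic reflecting rays}, Ergodic Theory Dynam. Systems 7 (1987), 597--609.

\bibitem{Vi} D. Visscher, \emph{A Franks' lemma for convex planar billiards}, Dyn. Syst. 30 (2015), 333--340.

\bibitem{W} M. Wojtkowski, \emph{Principles for the design of billiards with nonvanishing Lyapunov exponents}, Comm. Math. Phys. 105 (1986), 391--414.

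\bibitem{Y} L.-S. Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems 17 (1997), 483--504.

\end{thebibliography}

\end{document}
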